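\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\fG{\mathfrak G}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}


\title[Unions of $k$-planes and algebraicity]
{Projections, unions of $k$-planes in any codimension, and the algebraicity of small unions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A family of $k$-planes in $\R^d$ of dimension greater than $(k+1)(m-k)-k$ is shown
to have a union of positive $m$-dimensional Hausdorff measure. If that measure is
$\sigma$-finite, the family lies essentially in countably many $m$-planes. The proofs
use a new projection theorem and an algebraicity theorem for ruled sets.
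\end{abstract}

\maketitle

\section{Introduction}

Write $\fG(d,k)$ for the manifold of affine $k$-planes in $\R^d$, $\dim$ for Hausdorff
dimension, and $\cH^m$ and $\cL^m$ for Hausdorff and Lebesgue measure. For integers
$1\leq k<m\leq d$ put
\[
\alpha_m=(k+1)(m-k)-k .
\]
This is the dimension of the set of $k$-planes lying in a one-parameter family of
parallel $(m-1)$-planes. Part (a) of the following theorem is due to D.~Oberlin \cite{O}.
Part (b) was proved by Zahl \cite{Z} for $k=1$ and by Gan \cite{G} for all $k$, after
work of Falconer and Mattila \cite{FM}, of H\'era, Keleti and M\'ath\'e \cite{HKM}, and,
over finite fields, of R.~Oberlin \cite{RO}.

\begin{theorem}\label{known}
Let $S\subset\fG(d,k)$ be compact with $\dim S>\alpha_m$.

{\rm (a)} If $m=d$, then $\bigcup_{\pi\in S}\pi$ has positive Lebesgue measure.

{\rm (b)} For any $m$, $\bigcup_{\pi\in S}\pi$ has dimension at least $m$.
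\end{theorem}

\noindent Two questions are left open. Does the union in (b) have positive
$m$-dimensional measure, as it does in (a)? And what does a family look like when its
union is as small as this allows? For algebraic families the second question is
answered by a classical theorem of B.~Segre \cite{S}: an irreducible $m$-dimensional
variety containing a family of $k$-planes of dimension greater than $\alpha_m$ is an $m$-plane.

We answer the first question affirmatively, and we prove Segre's theorem with the
variety replaced by an arbitrary set of $\sigma$-finite $\cH^m$ measure. There are two
ingredients. One is a projection theorem, which also gives a proof of the
theorems of Zahl and Gan that uses neither multilinear Kakeya nor Brascamp--Lieb
inequalities. The other says that a set of $\sigma$-finite $\cH^m$ measure which is ruled
in $m$ independent directions, by lines or by other rational curves, is algebraic.
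No smoothness or rectifiability is assumed.

Put $n=d-k$ and $Y=(\R^n)^{k+1}$. For $y=(y_0,\dots,y_k)\in Y$ and $x\in\R^k$ let
\[
P_xy=y_0+\sum_{i=1}^k x_iy_i,\qquad \pi_y=\{(x,P_xy):x\in\R^k\}.
\]
The map $y\mapsto\pi_y$ is a chart on $\fG(d,k)$, and the charts obtained from it by
permuting the coordinates of $\R^d$ cover $\fG(d,k)$. The image of a measure $\mu$
under a map $g$ is written $g\mu$. We call $\mu$ \emph{$\alpha$-dimensional} if it is a
compactly supported nonnegative Borel measure with $\mu(B(y,r))\lesssim r^\alpha$ for all balls.

\begin{theorem}\label{projections}
Suppose $1\leq\ell\leq n$ is an integer, $k-1<\beta\leq k$, and
\begin{equation}\label{hyp}
\alpha+\beta>(k+1)\ell .
\end{equation}
Let $\lambda$ be a $\beta$-dimensional measure on $\R^k$ and $\mu$ an $\alpha$-dimensional
measure on $Y$. Then for almost every $\ell\times n$ matrix $A$ and $\lambda$-almost
every $x$ the following hold.

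{\rm (a)} $AP_x\mu$ has a density in $L^p(\R^\ell)$ for some $p>1$. In particular
$P_x\mu\ll\cH^\ell$.

{\rm (b)} If $G\subset Y$ is a Borel set and $\dim\{y\in G:AP_xy=w\}<\alpha-\ell$ for
almost every $w\in\R^\ell$, then $\mu(G)=0$.
\end{theorem}

For a Borel set $E\subset\R^d$ define the Borel set
\[
S(E)=\{\pi\in\fG(d,k):\cH^k(E\cap\pi)>0\}.
\]

\begin{theorem}\label{unions}
If $\dim S(E)>\alpha_m$, then $\cH^m(E)>0$. In particular, the union of any family of
$k$-planes of dimension greater than $\alpha_m$ has positive $\cH^m$ measure.
\end{theorem}

To state the algebraicity theorem we need a measure-theoretic notion of a ruled set.
A \emph{ruling} consists of a finite measure $\sigma$ on a standard Borel space $\Omega$,
a Borel set $F\subset\Omega\times[0,1]$, and a Borel map
$\gamma:\Omega\times[0,1]\to\R^d$ such that each $\gamma(\omega,\cdot)$ has rational
functions without poles on $[0,1]$ as coordinates. Segments and arcs of circles are
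examples of such curves. Put
\[
\rho=(\sigma\times\cL^1)|_F,\qquad \nu=\gamma\rho,
\]
and disintegrate $\rho=\int\rho_z\,d\nu(z)$ over the fibers of $\gamma$. Write
$\gamma'=\partial\gamma/\partial t$. The ruling has \emph{rank at least $m$} if, for
$\nu$-almost every $z$, no linear subspace of dimension $m-1$ contains $\gamma'$
$\rho_z$-almost everywhere. Thus the curves through a typical point span at least $m$ directions.

\begin{theorem}\label{algebraic}
Suppose a ruling has rank at least $m$ and its measure $\nu$ is carried by a Borel set $E$
of $\sigma$-finite $\cH^m$ measure. Then $\nu$ is carried by a countable union of real
algebraic sets of dimension at most $m$.
\end{theorem}

Two distinct $m$-planes meet in an $\cH^m$-null set. So a set of $\sigma$-finite $\cH^m$
measure meets only countably many $m$-planes in positive measure. The extension of
Segre's theorem reads as follows.

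\begin{theorem}\label{rigidity}
Let $E\subset\R^d$ be a Borel set of $\sigma$-finite $\cH^m$ measure, and let
$\Pi_1,\Pi_2,\dots$ be the $m$-planes, if any, with $\cH^m(E\cap\Pi_i)>0$. Then
\[
\dim\{\pi\in S(E):\pi\not\subset\Pi_i\text{ for all }i\}\leq\alpha_m .
\]
\end{theorem}

\noindent For instance, if a set of finite area in $\R^3$ contains a family of lines of
dimension greater than $1$, then all but a subfamily of dimension at most $1$ lie in
countably many planes. The number $\alpha_m$ is best possible in Theorem \ref{unions}
and, when $m<d$, in Theorem \ref{rigidity}.

In \S2 we prove three lemmas, and in \S3 we prove Theorems \ref{projections}--\ref{rigidity}.
Examples and further remarks are collected in \S4.

\section{Lemmas}

In this section the hypotheses of Theorem \ref{projections} are in force and balls are
closed. We normalize so that $\lambda$ is a probability measure and
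\begin{equation}\label{normal}
\supp\mu\subset B(0,1),\qquad \mu(B(y,r))\leq r^\alpha\quad(y\in Y,\ r>0).
\end{equation}
The total mass $\|\mu\|$ is then at most $1$. Implied constants may depend on the
exponents, the dimensions, $\lambda$, and fixed cutoff functions, but not on $\mu$.

Let $A$ be a random $\ell\times n$ matrix whose law has a smooth radial density on
$\R^{\ell n}$, supported in the unit ball and positive near $0$. Then $|Av|\leq|v|$. By
rotation invariance there is $h\in C_c^\infty(\R^\ell)$ such that
\begin{equation}\label{law}
Av\text{ has density }|v|^{-\ell}h(w/|v|)\text{ for every }v\neq0 .
\end{equation}
The symbol $\E$ denotes the average over $A$ and an independent $x$ with law $\lambda$,
and $\E_A$ the average over $A$ alone. We put $Ay=(Ay_0,\dots,Ay_k)$ and use $P_x$ on
$(\R^\ell)^{k+1}$ as well, so that $AP_x=P_xA$.

For a function $\psi$ on $\R^\ell$ let $\psi_\delta=\delta^{-\ell}\psi(\cdot/\delta)$.
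Call a real $\psi\in C_c^\infty(\R^\ell)$ \emph{admissible} if its moments of orders
$0,\dots,d$ vanish. Fix a real $\Phi\in C_c^\infty(B(0,1/2))$ with integral $1$ whose
moments of orders $1,\dots,d$ vanish.

The first lemma is a single-scale form of Lemma 2.1 of \cite{O}, and the proof is
essentially the one given there.

\begin{lemma}\label{L2}
Let $\psi$ be admissible and $0<\delta\leq1$. Let $\mu'$ be a measure on the unit ball of
$(\R^\ell)^{k+1}$ giving mass at most $\kappa$ to every ball of radius $\delta$. Then
\[
\int\|\psi_\delta*P_x\mu'\|_2^2\,d\lambda(x)\lesssim
\kappa\,\delta^{\beta-(k+1)\ell}\,\|\mu'\| .
\]
\end{lemma}

\begin{proof}
Put $N=(k+1)\ell$ and $q_x(\xi)=(\xi,x_1\xi,\dots,x_k\xi)$, so that
$\widehat{P_x\mu'}(\xi)=\widehat{\mu'}(q_x(\xi))$. Take $\theta\in C_c^\infty(\R^N)$ equal
to $1$ on the unit ball. Then $|\widehat{\mu'}|^2\lesssim|\widehat{\mu'}|^2*|\widehat\theta|$,
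and the left side is $\lesssim\int|\widehat{\mu'}(p)|^2W(p)\,dp$, where
\[
W(p)=\iint|\widehat\psi(\delta\xi)|^2\,|\widehat\theta(q_x(\xi)-p)|\,d\lambda(x)\,d\xi .
\]
For $x\in\supp\lambda$ we have $1+\delta|p|\lesssim(1+\delta|\xi|)(1+|q_x(\xi)-p|)$.
Hence, with $p=(p_0,\dots,p_k)$,
\[
|\widehat\theta(q_x(\xi)-p)|\lesssim
\Big(\frac{1+\delta|\xi|}{(1+\delta|p|)(1+|\xi-p_0|)(1+|q_x(\xi)-p|)}\Big)^{2N}.
\]
Since $|q_x(\xi)-q_{x'}(\xi)|=|x-x'||\xi|$, the $\lambda$-integral of
$(1+|q_x(\xi)-p|)^{-2N}$ is $\lesssim|\xi|^{-\beta}$. Also
$|\widehat\psi(\delta\xi)|^2(1+\delta|\xi|)^{2N}\lesssim(\delta|\xi|)^\beta$. Therefore
$W(p)\lesssim\delta^\beta(1+\delta^2|p|^2)^{-N}$. The Fourier transform $G$ of
$(1+|p|^2)^{-N}$ is bounded and rapidly decreasing, so
\[
\int\frac{|\widehat{\mu'}(p)|^2\,dp}{(1+\delta^2|p|^2)^{N}}
=\delta^{-N}\iint G\Big(\frac{y-y'}\delta\Big)\,d\mu'(y)\,d\mu'(y')
\lesssim\delta^{-N}\kappa\,\|\mu'\| .\qedhere
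\]
\end{proof}

Lemma \ref{L2} cannot be applied to $A\mu$ directly, because $A\mu$ may have much smaller
dimension than $\mu$. This happens for a large family of parallel planes. The next lemma
gets around the difficulty. Where the sections $P_x\mu$ are spread out, the average over
$A$ already gives a gain. Where they are concentrated, $A$ is almost injective on them,
and so it is almost injective on the planes.

\begin{lemma}\label{split}
There is $\eta\in(0,1)$ with the following property. Let $\psi$ be admissible,
$0<\delta\leq1$ and $T\geq1$. Then $\mu=\mu^1+\mu^2+\mu^3$, where the $\mu^i$ are
nonnegative measures depending measurably on $(A,x)$,
\begin{equation}\label{splitest}
\E\|\psi_\delta*AP_x\mu^1\|_2^2\lesssim T\delta^\eta\|\mu\|,\qquad
\E\|\mu^2\|\lesssim\delta^\eta\|\mu\|,
\end{equation}
and $\mu^3$ is carried by the set of $y$ such that
\begin{equation}\label{irregular}
P_x\mu\big(B(P_xy,r)\big)>Tr^\ell\quad\text{for some }r\geq\delta .
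\end{equation}
\end{lemma}

\begin{proof}
Partition $\R^n$ into a grid of cubes $q$ with side $\delta$ and centers $c_q$. Given
$x\in\supp\lambda$, call $q$ \emph{light} if $P_x\mu(q)\leq T\delta^{\ell+\eta}$. Let $H_x$ be
the set of cubes which are not light and satisfy
\[
P_x\mu(B(c_q,r))\leq(1+\sqrt n)^\ell\,Tr^\ell\quad\text{for all }r\geq\delta .
\]
If the cube containing $P_xy$ is neither light nor in $H_x$, then \eqref{irregular} holds.

The cubes of $H_x$ lie in a fixed bounded set. For $q\in H_x$ and $r\geq\delta$, the number
of $q'\in H_x$ with $|c_q-c_{q'}|\leq r$ is $\lesssim\delta^{-\eta}(r/\delta)^\ell$. With $C_1$
a large constant, put
\[
N(A,x,q)=\#\{q'\in H_x:|A(c_q-c_{q'})|\leq C_1\delta\}.
\]
By \eqref{law}, the probability that $|Av|\leq C_1\delta$ is $\lesssim(\delta/|v|)^\ell$.
Summing over dyadic distances gives
$\E_AN(A,x,q)\lesssim\delta^{-\eta}\log(2/\delta)\lesssim\delta^{-2\eta}$ for $q\in H_x$. Let
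\[
H_{A,x}=\{q\in H_x:N(A,x,q)\leq\delta^{-4\eta}\}.
\]
A given $q\in H_x$ fails to be in $H_{A,x}$ with probability $\lesssim\delta^{2\eta}$.

Let $X(y)$ be the set of $x\in\supp\lambda$ for which $P_xy$ lies in a cube of $H_x$, and
define $X_A(y)$ in the same way using $H_{A,x}$. Put
\[
U=\{y:\lambda(X(y))\geq2\delta^\eta\},\qquad
U_A=\{y\in U:\lambda(X_A(y))\geq\delta^\eta\}.
\]
Since $\E_A\lambda(X(y)\setminus X_A(y))\lesssim\delta^{2\eta}$, a given $y$ lies in
$U\setminus U_A$ with probability $\lesssim\delta^\eta$. Let $V_x$ be the set of $y\notin U$
for which $P_xy$ lies in a light cube. Define
\[
\mu^1=\mu|_{U_A}+\mu|_{V_x},\qquad
\mu^2=\mu|_{U\setminus U_A}+\mu|_{\{y\notin U:\ x\in X(y)\}},
\]
and let $\mu^3$ be the rest of $\mu$. The assertions about $\mu^2$ and $\mu^3$ follow from
what has been said. It remains to estimate the two parts of $\mu^1$.

Fix $x$. The measure $\omega=P_x(\mu|_{V_x})$ does not depend on $A$ and gives mass at most
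$T\delta^{\ell+\eta}$ to each cube. The function $\Psi=\psi*\psi(-\,\cdot)$ is admissible.
Thus \eqref{law} and Taylor's theorem for $h$ give
\[
|\E_A\Psi_\delta(Av)|\lesssim\delta^{-\ell}(1+|v|/\delta)^{-n-1}.
\]
Consequently
\begin{equation}\label{light}
\E_A\|\psi_\delta*A\omega\|_2^2=\iint\E_A\Psi_\delta(A(z-z'))\,d\omega(z)\,d\omega(z')
\lesssim T\delta^\eta\|\mu\| .
\end{equation}

Now fix $A$. We claim that for every ball $B\subset(\R^\ell)^{k+1}$ of radius $\delta$,
\begin{equation}\label{claim}
\mu\{y\in U_A:Ay\in B\}\lesssim\delta^{\alpha-C_2\eta},\qquad
C_2=5(k+1)+\frac{k\alpha}{\beta-k+1}.
\end{equation}
The $s$-neighborhood of a hyperplane in $\R^k$ has $\lambda$-measure $\lesssim s^{\beta-k+1}$.
This is at most $\delta^\eta/2$ if $s=c\,\delta^{\eta/(\beta-k+1)}$ with $c$ small. Call
$(x^0,\dots,x^k)\in(\supp\lambda)^{k+1}$ \emph{spread} if each $x^i$ with $i\geq1$ is at distance
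more than $s$ from the affine hull of its predecessors. The matrix with rows $(1,x^i)$ then has
bounded entries and determinant at least $s^k$ in absolute value. So
\begin{equation}\label{invert}
|y|\lesssim s^{-k}\max_i|P_{x^i}y|\qquad(y\in Y).
\end{equation}
For $y\in U_A$, the spread tuples in $X_A(y)^{k+1}$ have $\lambda^{k+1}$-measure at least
$(\delta^\eta/2)^{k+1}$.

Fix a spread tuple, and consider the set of $y$ with $Ay\in B$ and $x^i\in X_A(y)$ for all $i$.
If $y^*$ and $y$ are in this set, then $|AP_{x^i}(y-y^*)|\lesssim\delta$. Provided $C_1$ was
chosen large enough, the cube containing $P_{x^i}y$ is therefore among those counted by
$N(A,x^i,q_i^*)$, where $q_i^*\in H_{A,x^i}$ contains $P_{x^i}y^*$. By \eqref{invert}, the set is
covered by at most $\delta^{-4(k+1)\eta}$ sets of diameter $\lesssim\delta s^{-k}$. Its measure is
thus $\lesssim\delta^{-4(k+1)\eta}(\delta s^{-k})^\alpha$. Integrating over spread tuples gives
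\eqref{claim}.

By \eqref{hyp} we may choose $\eta$ so that $\alpha+\beta-(k+1)\ell\geq(C_2+1)\eta$.
Lemma \ref{L2}, applied to $A(\mu|_{U_A})$, now gives
\[
\int\|\psi_\delta*AP_x(\mu|_{U_A})\|_2^2\,d\lambda(x)\lesssim\delta^\eta\|\mu\| .
\]
Together with \eqref{light}, this proves \eqref{splitest}.
\end{proof}

The last lemma will show that $\mu^3$ is small. We stop at the first scale at which the
projected density is large, and at that scale $\mu^3$ contributes nothing. The splitting into
high and low frequencies is of the kind used in \cite{GSW}.

\begin{lemma}\label{stop}
Write $\nu=AP_x\mu$. For $0<\epsilon<1$ and $K\geq1$,
\[
\E\,\nu\{w:\nu(B(w,r))>Kr^{\ell-\epsilon}\text{ for some }r\leq1\}
\lesssim_\epsilon K^{-\eta/\ell}\|\mu\| .
\]
\end{lemma}

\begin{proof}
Fix $\chi\in C_c^\infty(B(0,3))$ with $\chi\geq0$ and $\chi=1$ on $B(0,2)$. Choose $L\geq8$ with
$L^\epsilon\geq2\|\chi\|_1\|\Phi\|_\infty$. The function $\psi=\chi-\chi*\Phi_L$ is admissible, and
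both of its terms are supported in $B(0,L-1)$. For $i\geq0$ put
\[
\delta_i=L^{-i},\qquad T_i=K\delta_i^{-\epsilon},\qquad
a_i(w)=\delta_i^{-\ell}\nu(B(w,\delta_i)).
\]
Let $B_i$ be the set of $w$ with $a_i(w)>T_i$ and $a_j(w)\leq T_j$ for all $j<i$. Since
$\|\nu\|\leq1$, the set $B_i$ is empty unless $\delta_i<K^{-1/\ell}$. In particular $B_0$ is empty.

Fix $i\geq1$ and write $\delta=\delta_i$. Suppose $w\in B_i$ and $|w'-w|\leq\delta$. Then
$\chi_\delta*\nu(w')>T_i$, while
\[
|(\chi*\Phi_L)_\delta*\nu(w')|\leq\|\chi\|_1\|\Phi\|_\infty\,a_{i-1}(w)\leq T_i/2 .
\]
Thus $\psi_\delta*\nu(w')\geq T_i/2$. The definition of $B_i$ also gives
\begin{equation}\label{growth}
\nu(B(w,r))\leq L^\ell T_i\,r^\ell\qquad(w\in B_i,\ r\geq\delta).
\end{equation}
So if $|AP_xy-w|\leq L\delta$ and $r\geq\delta$, then
\[
P_x\mu(B(P_xy,r))\leq\nu(B(w,r+L\delta))\leq(2L^2)^\ell T_i\,r^\ell .
\]
Apply Lemma \ref{split} with $T=(2L^2)^\ell T_i$. The last display shows that
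$\psi_\delta*AP_x\mu^3(w')=0$. Hence
\[
|\psi_\delta*AP_x\mu^1|+|\psi_\delta*AP_x\mu^2|\geq T_i/2
\]
on the $\delta$-neighborhood $N_i$ of $B_i$. Covering $B_i$ by the $\delta$-balls about a maximal
$\delta$-separated subset, and using \eqref{growth} and Chebyshev's inequality, we get
\[
\nu(B_i)\lesssim T_i\,\cL^\ell(N_i)\lesssim T_i^{-1}\|\psi_\delta*AP_x\mu^1\|_2^2+\|\mu^2\| .
\]
By \eqref{splitest}, $\E\nu(B_i)\lesssim\delta_i^\eta\|\mu\|$, and so
$\E\nu(\bigcup_iB_i)\lesssim K^{-\eta/\ell}\|\mu\|$. Off this union we have
$\nu(B(w,r))\leq L^\ell Kr^{\ell-\epsilon}$ for all $r\leq1$. This proves the lemma with
$L^\ell K$ in place of $K$, and for $K<L^\ell$ the lemma is trivial.
\end{proof}

\section{Proofs of the theorems}

\noindent{\it Proof of Theorem \ref{projections}:}
After dilating and multiplying by constants we may use the normalizations of \S2. The
conclusions are unchanged when $A$ is multiplied by a nonzero scalar, so it suffices to prove
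them almost surely for the random matrix of \S2. Write $\nu=AP_x\mu$.

Apply Lemma \ref{split} with $\psi=\Phi-\Phi_2$, dyadic $\delta\leq1$, and $T=\delta^{-\eta/2}$.
If \eqref{irregular} holds, then $r<1$ and
\[
\nu(B(AP_xy,r))>Tr^\ell\geq\delta^{-\eta/4}r^{\ell-\eta/4}.
\]
So Lemma \ref{stop} gives $\E\|\mu^3\|\lesssim\delta^c\|\mu\|$ with $c=\eta^2/(4\ell)$. It follows that
\[
\Phi_\delta*\nu-\Phi_{2\delta}*\nu=g_\delta+b_\delta,\qquad
\E\|g_\delta\|_2^2+\E\|b_\delta\|_1\lesssim\delta^c\|\mu\|,
\]
where $g_\delta$ comes from $\mu^1$ and $b_\delta$ from $\mu^2+\mu^3$. Fix a dyadic $\delta_0\leq1$ and
sum over $\delta<\delta_0$. Almost surely the two series converge, in $L^2$ and in $L^1$
respectively. Hence $\nu$ has a density $f$, and
\[
f=\Phi_{\delta_0}*\nu+g+b,\qquad \E\|g\|_2^2+\E\|b\|_1\lesssim\delta_0^c\|\mu\| .
\]
Put $K=2\|\Phi\|_\infty\delta_0^{-\ell}$. Where $f>K$ we have $f\leq2(|g|+|b|)$, and therefore
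$f\lesssim|g|^2/K+|b|$. Thus for all $K\geq1$,
\begin{equation}\label{tail}
\E\int_{\{f>K\}}f\lesssim K^{-c/\ell}\|\mu\| .
\end{equation}
This proves (a) for $1<p<1+c/\ell$.

For (b), let $Q\subset Y$ be a dyadic cube of diameter $r\leq1$, and let $f_Q$ be the density of
$AP_x(\mu|_Q)$. Translate the center of $Q$ to the origin, dilate by $1/r$, and multiply the measure
by $r^{-\alpha}$. This turns $\mu|_Q$ into a measure satisfying \eqref{normal}. For $\epsilon>0$,
\eqref{tail} with $K=r^{-\epsilon}$ therefore gives
\[
\E\,\mu\{y\in Q:f_Q(AP_xy)>r^{\alpha-\ell-\epsilon}\}\lesssim r^{\epsilon c/\ell}\mu(Q).
\]
The right side is summable over all such $Q$. So almost surely, for $\mu$-almost every $y$, we have
$f_Q(AP_xy)\leq(\operatorname{diam}Q)^{\alpha-\ell-\epsilon}$ for all small dyadic $Q$ containing $y$.

Disintegrate $\mu=\int\mu_wf(w)\,dw$ over the fibers of $AP_x$. For $\nu$-almost every $w$ we have
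$\mu_w(Q)=f_Q(w)/f(w)$ for all $Q$. By the mass distribution principle, $\mu_w$ vanishes on sets of
dimension less than $\alpha-\ell-\epsilon$. Letting $\epsilon\to0$ along a sequence proves (b). \qed

\medskip

\noindent{\it Proof of Theorem \ref{unions}:}
Put $\ell=m-k$, so that $\alpha_m=(k+1)\ell-k$. After a permutation of coordinates, Frostman's lemma
gives $\alpha>\alpha_m$ and a nonzero $\alpha$-dimensional measure $\mu$ carried by
$\{y:\pi_y\in S(E)\}$. Let $\lambda$ be Lebesgue measure on a ball $B(0,R)\subset\R^k$, and put
\begin{equation}\label{setup}
\begin{gathered}
F_0=\{(x,y)\in B(0,R)\times Y:(x,P_xy)\in E\},\\
\rho^0=(\lambda\times\mu)|_{F_0}.
\end{gathered}
\end{equation}
For large $R$ we have $\rho^0\neq0$. Let $\nu^0$ be the image of $\rho^0$ under
$(x,y)\mapsto(x,P_xy)$. It is carried by $E$.

Theorem \ref{projections} applies with $\beta=k$. Fix $A$ for which its conclusions hold for
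$\lambda$-almost every $x$. By (a), the image of $\nu^0$ under the linear map
$(x,x')\mapsto(x,Ax')$ from $\R^d$ to $\R^m$ is absolutely continuous. Hence
\begin{equation}\label{ac}
\nu^0\ll\cH^m,
\end{equation}
and $\cH^m(E)>0$. The second assertion follows because every $\cH^m$-null set lies in a Borel
$\cH^m$-null set. \qed

\medskip

\noindent{\it Proof of Theorem \ref{algebraic}:}
We use the following theorem of De Philippis and Rindler \cite[Corollary 1.12]{DR}. Let
$T_1,\dots,T_m$ be finite $\R^m$-valued measures on $\R^m$ whose divergences are finite measures.
Let $\zeta$ be a finite nonnegative measure with $\zeta\ll|T_i|$ for each $i$. If the vectors
$dT_i/d|T_i|$ span $\R^m$ at $\zeta$-almost every point, then $\zeta\ll\cL^m$.

The restriction of $\nu$ to a Borel set is again the measure of a ruling of rank at least $m$. By
exhaustion, it is therefore enough to assume $\nu\neq0$ and to find one algebraic set of dimension at
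most $m$ with positive $\nu$-measure. Let $e_1,\dots,e_m$ be the standard basis of $\R^m$, and let
$\epsilon\in(0,1/(2m))$ be a small constant, depending only on $m$, to be fixed below.

\smallskip
\emph{Step 1: reduction to a graph.}
For $\nu$-almost every $z$, the support of the law of $\gamma'$ under $\rho_z$ contains linearly
independent vectors $v_1,\dots,v_m$. Some $m\times d$ matrix $p$ with rational entries then satisfies
$|pv_i-e_i|<\epsilon$ for all $i$.

Given such a matrix $p$, closed rational intervals $I_1,\dots,I_m\subset[0,1]$, and an integer $q$,
let $\Omega_i$ be the Borel set of $\omega$ such that $|p\gamma'(\omega,t)-e_i|\leq\epsilon$ on $I_i$
and $\gamma(\omega,\cdot)$ has degree at most $q$. The latter means that, over a common denominator,
its coordinates involve only polynomials of degree at most $q$. Since $\gamma'$ is continuous in $t$,
for almost every $z$ some choice of these data gives $\rho_z(\Omega_i\times I_i)>0$ for all $i$. There
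are countably many choices, so one of them works on a Borel set $Z\subset E$ with $\nu(Z)>0$. With
$\rho_i=(\sigma\times\cL^1)|_{\Omega_i\times I_i}$ we then have
\begin{equation}\label{dominate}
\nu|_Z\ll\gamma\rho_i,\qquad i=1,\dots,m .
\end{equation}

For $a\in L^1(\rho_i)$ let $T_i[a]$ be the image under $p\gamma$ of the vector measure
$a\,p\gamma'\,d\rho_i$. Its total variation is at most $2\|a\|_{L^1(\rho_i)}$, and for a test function $u$
\begin{equation}\label{div}
\int\nabla u\cdot dT_i[a]=\int_{\Omega_i}\int_{I_i}a(\omega,t)\,
\frac{d}{dt}u(p\gamma(\omega,t))\,dt\,d\sigma(\omega).
\end{equation}
In particular $\dv T_i[1]$ is a finite measure. The density of $T_i[1]$ with respect to
$p\gamma\rho_i$ is within $\epsilon$ of $e_i$. So \eqref{dominate} and the theorem just quoted give
$p(\nu|_Z)\ll\cL^m$.

By Eilenberg's inequality \cite[Theorem 7.7]{M}, $E\cap p^{-1}(w)$ is countable for almost every $w$.
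After a $\nu$-null set is removed, the Lusin--Novikov theorem \cite[Theorem 18.10]{K} therefore splits
$Z$ into countably many Borel sets on which $p$ is injective. Shrinking $Z$, we may assume that $p$ is
injective on $Z$, that $G=p(Z)$ is a bounded Borel set of positive measure, and that $p(\nu|_Z)$ is
equivalent to $\cL^m|_G$. Let $h=(h_1,\dots,h_d):G\to Z$ be the inverse of $p|_Z$. By \eqref{dominate}
there are nonnegative $a_i\in L^1(\rho_i)$, vanishing where $\gamma\notin Z$, such that
\begin{equation}\label{weights}
\text{the image of }a_i\,d\rho_i\text{ under }p\gamma\text{ is }\cL^m|_G .
\end{equation}
Consequently $T_i[a_i]=b_i\,\cL^m|_G$ for a vector field $b_i$ with $|b_i-e_i|\leq\epsilon$.

\smallskip
\emph{Step 2: a polynomial relation.}
Fix $j\in\{1,\dots,d\}$. We claim that some nonzero polynomial $P$ on $\R^{m+1}$ satisfies
$P(w,h_j(w))=0$ on a subset of $G$ of positive measure.

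Suppose not. For small dyadic $\delta$, the set $G$ meets $O(\delta^{-m})$ dyadic cubes $Q$ of side
$\delta$. By our assumption the odd map
\[
P\mapsto\Big(\int_{G\cap Q}\sgn P(w,h_j(w))\,dw\Big)_Q
\]
is continuous on the nonzero polynomials of any bounded degree. The Borsuk--Ulam theorem gives a nonzero
$P$, of degree at most $D=O(\delta^{-m/(m+1)})$, such that
\[
s(w)=1_G(w)\,\sgn P(w,h_j(w))
\]
has integral zero on every $Q$. So $|s|=1_G$ almost everywhere and $s$ oscillates at scale $\delta$,
although $P$ changes sign only $O(D)=o(1/\delta)$ times along each curve. We show that this is impossible.

Put $S=\sgn P(p\gamma,\gamma_j)$, a function of $(\omega,t)$. Where $a_i\neq0$ it equals $s(p\gamma)$, so
$T_i[a_iS]=sb_i\,\cL^m$. Let $\tau>0$. Choose $\tilde a_i$, independent of $\delta$, with
$\|a_i-\tilde a_i\|_{L^1(\rho_i)}\leq\tau$, where $\tilde a_i$ is a finite sum of products of a bounded
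Borel function of $\omega$ and a smooth function of $t$. Then
\begin{equation}\label{gradient}
\partial_is=\dv U_i+\dv V_i+\dv W_i,
\end{equation}
where
\[
U_i=s(e_i-b_i),\qquad V_i=T_i[(a_i-\tilde a_i)S],\qquad W_i=T_i[\tilde a_iS].
\]
For $\omega\in\Omega_i$, the function $t\mapsto P(p\gamma,\gamma_j)$ either vanishes identically or has at
most $qD$ zeros. Integrating by parts in \eqref{div}, we obtain the last of the estimates
\begin{equation}\label{three}
\|U_i\|_2^2\leq\epsilon^2\cL^m(G),\qquad \|V_i\|\leq2\tau,\qquad \|\dv W_i\|\leq C_\tau D,
\end{equation}
in which $C_\tau$ does not depend on $\delta$. The first two are immediate.

Fix $\varphi$ with $\widehat\varphi\in C_c^\infty(\R^m)$ equal to $1$ near $0$, and put
$\varphi_r=r^{-m}\varphi(\cdot/r)$. Define $K_i$ by
\[
\widehat{K_i}(\xi)=\frac{(1-\widehat\varphi(r\xi))\,\xi_i}{2\pi\sqrt{-1}\,|\xi|^2}.
\]
Then $s-\varphi_r*s=\sum_iK_i*\partial_is$ and $\|K_i\|_1\lesssim r$. By the Mikhlin multiplier theorem,
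the operators $U\mapsto K_i*\dv U$ are bounded on $L^2$ and of weak type $(1,1)$, uniformly in $r$. Insert
\eqref{gradient}, convolve with a nonnegative approximate identity, use \eqref{three}, and pass to the
limit by Fatou's lemma. The result is
\begin{equation}\label{weak}
\cL^m\{|s-\varphi_r*s|>1/2\}\leq C_m\big(\epsilon^2\cL^m(G)+\tau+C_\tau\,rD\big),
\end{equation}
where $C_m$ depends only on $m$. We fix $\epsilon$ so that $C_m\epsilon^2\leq1/2$.

Take $r=\delta^{(2m+1)/(2m+2)}$, so that $\delta/r\to0$ and $rD\to0$ as $\delta\to0$. Since $s$ has
integral zero on each $Q$, we have $\|\varphi_r*s\|_\infty\lesssim\delta/r$. The left side of \eqref{weak}
is therefore at least $\cL^m(G)$ for small $\delta$. Letting $\delta\to0$ and then $\tau\to0$ gives
$\cL^m(G)=0$. This contradiction proves the claim.

\smallskip
\emph{Step 3: conclusion.}
Step 2 applies equally to any Borel subset of $G$ of positive measure. Using it $d$ times, we find nonzero
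polynomials $P_1,\dots,P_d$ with $P_j(w,h_j(w))=0$ for all $j$ on a common set of positive measure. The
set $N$ of $w$ for which some $P_j(w,\cdot)$ vanishes identically is a proper algebraic subset of $\R^m$. Thus
\[
\{z\in\R^d:pz\notin N,\ P_j(pz,z_j)=0\text{ for }j=1,\dots,d\}
\]
has positive $\nu$-measure. This set is semialgebraic and $p$ is finite-to-one on it. So it has dimension
at most $m$, and the same is true of its Zariski closure \cite[\S2.8]{BCR}. \qed

\medskip

\noindent{\it Proof of Theorem \ref{rigidity}:}
Suppose the conclusion fails. Repeat the construction in the proof of Theorem \ref{unions}, now with $\mu$
carried by those $y$ for which $\pi_y\in S(E)$ lies in no $\Pi_i$. We keep the notation
$\ell,\alpha,A,F_0,\rho^0,\nu^0$ of that proof, and write $\rho^0=\int\rho^0_z\,d\nu^0(z)$.

We first claim that, for $\nu^0$-almost every $z$, the planes $\pi_y$ with $(x,y)\in\supp\rho^0_z$ do not all
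lie in one $(m-1)$-plane. Suppose that they do for all $z$ in a Borel set $Z_0$ of positive measure. Then the
Borel set
\[
G=\{(x,y)\in F_0:z=(x,P_xy)\in Z_0,\ (x,y)\in\supp\rho^0_z\}
\]
has positive $\lambda\times\mu$ measure. By Eilenberg's inequality, for almost every $(x,w)\in\R^m$ there are
only countably many points $(x,x')\in E$ with $Ax'=w$. The $k$-planes through a given point of a given
$(m-1)$-plane form a manifold of dimension $k(\ell-1)$. So for almost every $(x,w)$,
\[
\dim\{y:(x,y)\in G,\ AP_xy=w\}\leq k(\ell-1)<\alpha-\ell .
\]
By Theorem \ref{projections}(b), almost every $x$-section of $G$ is $\mu$-null. This contradiction proves the claim.

Now let $\Omega$ be the set of $(x,v,y)\in\R^k\times\R^k\times Y$ with $|x|\leq R+1$ and $|v|\leq1$, with the
measure $dx\,dv\,d\mu(y)$. Put
\[
\gamma(x,v,y,t)=(x+tv,P_{x+tv}\,y),\qquad F=\{(x,v,y,t):(x+tv,y)\in F_0\}.
\]
In the variables $((x+tv,y),v,t)$, the measure $\rho$ of this ruling is the product of $\rho^0$, $dv$ and $dt$.
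Hence $\nu$ is a multiple of $\nu^0$, and by the claim the ruling has rank at least $m$. Theorem \ref{algebraic}
gives an algebraic set $Z$ of dimension at most $m$ with $\nu^0(Z)>0$.

A $k$-plane which meets $Z$ in positive $\cH^k$ measure lies in $Z$. The set $\{y:\pi_y\subset Z\}$ is algebraic,
so it is a finite union of connected smooth manifolds \cite[\S2.9]{BCR}. One of these, $M$, has
$\rho^0(\R^k\times M)>0$. In particular $\mu(M)>0$, and so
\begin{equation}\label{big}
\dim M\geq\alpha>\alpha_m=(k+1)(\ell-1)+1 .
\end{equation}
We will show that the planes $\pi_y$, $y\in M$, all lie in one $m$-plane $\Pi$. Then $\nu^0(E\cap\Pi)>0$, and by
\eqref{ac} the plane $\Pi$ is one of the $\Pi_i$. This contradicts the choice of $\mu$. What remains is a real form
of Segre's theorem, and we include the short argument.

Regard elements of $Y$ as $n\times(k+1)$ matrices, and let $T=T_yM$. The map $(x,y)\mapsto(x,P_xy)$ sends
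$\R^k\times M$ into $Z$, so it has rank at most $m$. Thus $\dim Tu\leq\ell$ for $u=(1,x)$, and hence for all
$u\in\R^{k+1}$. By \eqref{big}, some $u$ has $\dim Tu=\ell$. Put $W=Tu$, and choose $t_1,\dots,t_\ell\in T$ so that
the $t_iu$ span $W$.

Suppose $t\in T$ and $tu=0$. For $u'\in\R^{k+1}$ and $\epsilon\neq0$, the $\ell+1$ vectors $t_i(u+\epsilon u')$ and
$tu'$ lie in $T(u+\epsilon u')$, so they are dependent. Letting $\epsilon\to0$ shows that $tu'\in W$. If
$T\not\subset W^{k+1}$, we can complete $u$ to a basis with $k$ vectors $u'$ satisfying $Tu'\not\subset W$. For
these, $\dim(Tu'\cap W)\leq\ell-1$. Then $\dim T\leq\ell+k(\ell-1)$, contrary to \eqref{big}. So
$T\subset W^{k+1}$. The space $W=W(y)$ is the span of the columns of the elements of $T_yM$. It has constant
dimension, so it depends smoothly on $y$.

Let $\xi$ be a smooth local section of $W^\perp$. In local coordinates on $M$ we have
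$\xi^{\mathsf T}\partial_ay=0$, and differentiation gives
$(\partial_b\xi)^{\mathsf T}\partial_ay=(\partial_a\xi)^{\mathsf T}\partial_by$. Let $B(t)$ be the orthogonal
projection onto $W$ of the derivative of $\xi$ in the direction $t\in T$. Then
\[
B(t)^{\mathsf T}t'=B(t')^{\mathsf T}t\qquad(t,t'\in T).
\]
If $B$ has rank $r$, the columns of each $t'\in\ker B$ therefore lie in the $(\ell-r)$-dimensional space
$W\cap B(T)^\perp$. Thus $\dim T\leq r+(k+1)(\ell-r)$, and \eqref{big} forces $r=0$. So derivatives of sections
of $W^\perp$ are sections of $W^\perp$, and $W$ is constant on $M$. It follows that $M\subset y^*+W^{k+1}$ for any
$y^*\in M$. We may take $\Pi=\{(x,P_xy^*+w):x\in\R^k,\ w\in W\}$. \qed

\section{Comments}

\noindent (i) The example in \S4 of \cite{O}, placed in $\R^m\subset\R^d$, shows that Theorem \ref{unions} is
sharp. If $K\subset\R$ is a compact null set of dimension $1$, then $K\times\R^{m-1}$ is $\cH^m$-null and contains a
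family of $k$-planes of dimension $\alpha_m$. For Theorem \ref{rigidity} with $m<d$, take $E=C\times\R^{m-1}$, where
$C$ is the graph of $e^t$. This set contains a family of $k$-planes of dimension $\alpha_m$, but it meets every
$m$-dimensional algebraic set in measure zero. The same example shows that rank $m-1$ is not enough in
Theorem \ref{algebraic}.

\medskip

\noindent (ii) In Theorems \ref{algebraic} and \ref{rigidity}, $\sigma$-finiteness cannot be weakened to
$\dim E=m$. An uncountable family of parallel $m$-planes indexed by a set of box dimension zero has a union of
dimension $m$, and countably many planes or varieties do not suffice. We have not proved a structure theorem for
unions of dimension $m$ or slightly more.

\medskip

\noindent (iii) Theorem \ref{unions} contains the fractional estimates of \cite{Z} and \cite{G}. Suppose
$\dim S(E)\geq(k+1)(m-k-1)+b$ with $0<b\leq1$. For $0<\epsilon<b$, let $K\subset\R$ be a Cantor set whose Hausdorff and
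box dimensions equal $1-b+\epsilon$. The planes $\pi\times\{t\}\subset\R^{d+1}$, with $\pi\in S(E)$ and $t\in K$, form
a family of dimension greater than $\alpha_m$. So $m\leq\dim(E\times K)\leq\dim E+1-b+\epsilon$, and hence
$\dim E\geq m-1+b$.

\medskip

\noindent (iv) By Frostman's lemma, Theorem \ref{projections} yields an exceptional set estimate. For compact
$S\subset Y$,
\[
\dim\{x\in\R^k:\cH^\ell(P_xS)=0\}\leq\max\{k-1,\ (k+1)\ell-\dim S\}.
\]
For $\ell=n$ this follows from Theorem 1.2 of \cite{O}. When $n$ is large the term $k-1$ is needed, since the $y$ with
$P_xy=0$ for all $x$ in a given hyperplane form an $n$-dimensional space.

\medskip

\noindent (v) Theorem \ref{algebraic} reduces questions about multiply ruled sets of $\sigma$-finite measure to
algebraic geometry. For example, a set of $\sigma$-finite area which carries a ruling of rank two by circles or
conics is, up to a $\nu$-null set, covered by countably many algebraic surfaces.

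\medskip

\noindent (vi) Two devices in Step 2 of the proof of Theorem \ref{algebraic} are borrowed. Bisecting many small cubes
by one polynomial and then counting zeros along lines is the method of Guth \cite{Gu}. The use of a weak type $(1,1)$
estimate to absorb a perturbation of constant directions follows \cite{DR}.

\end{document}
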